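\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\forksym}{\vcenter{\hbox{\ooalign{\hfil$|$\hfil\cr
  \lower.9ex\hbox{$\smile$}\cr}}}}
\newcommand{\nforksym}{\vcenter{\hbox{\ooalign{\hfil$\nmid$\hfil\cr
  \lower.9ex\hbox{$\smile$}\cr}}}}
\newcommand{\ind}{\mathrel{\forksym}}
\newcommand{\nind}{\mathrel{\nforksym}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\overline{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\SU}{SU}
\newcommand{\acleq}{\acl^{\mathrm{eq}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Stable forking and lowness fail for $\omega$-categorical simple theories}
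\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct $\omega$-categorical simple theories which are $2$-ample. From them we obtain an $\omega$-categorical graph of finite SU-rank, and an $\omega$-categorical structure of SU-rank $1$, in which the forking relation has the independence property. So the stable forking conjecture fails even in finite rank. We also obtain an $\omega$-categorical simple graph which is not low, answering a question of Casanovas and Wagner.
\end{abstract}

\section{Introduction}

Ampleness measures how much of the geometry of a projective space can be found in the forking relation of a theory. The $1$-ample theories are those which are not one-based, and the $2$-ample ones are those which are not CM-trivial. The free pseudospaces of \cite{BP,Te,BMZ} realize every finite degree of ampleness, and M\"uller and Tent \cite{MT} constructed $2$-ample geometries of finite Morley rank without an infinite field. None of these structures is $\omega$-categorical. As pointed out in \cite{Pa}, the known $\omega$-categorical simple theories, including those built by Hrushovski's method (see \cite{Ev}), were all CM-trivial.

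Two problems about $\omega$-categorical simple theories have been solved under the assumption of CM-triviality. The first is the \emph{stable forking conjecture} of Hart, Kim and Pillay, which says that in a simple theory forking is always witnessed by a stable formula. Palac\'in and Wagner \cite{PW} proved it for $\omega$-categorical supersimple CM-trivial theories, and Peretz \cite{Pe} treated elements of SU-rank $2$ in $\omega$-categorical theories. The general conjecture was recently refuted by Freitag and Mutchnik \cite{FM}. To our knowledge it remained open both for $\omega$-categorical theories and for theories of finite rank; see \cite{Mu} for a discussion of these cases. The second problem is the question of Casanovas and Wagner \cite{CW} whether every $\omega$-categorical simple theory is low (see also \cite{DM}). Palac\'in \cite{Pa} showed that the CM-trivial ones are.

We answer both negatively.

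\begin{theorem}\label{t:main}
\begin{enumerate}
\item There is an $\omega$-categorical supersimple graph of finite SU-rank in which the relation $x\nind y$ between vertices has the independence property.
\item There is an $\omega$-categorical structure of SU-rank $1$ in which the relation $\bar x\nind\bar y$ between tuples of a suitable length has the independence property.
\item There is an $\omega$-categorical simple graph whose edge relation is not low.
\end{enumerate}
None of these structures has stable forking, even after naming parameters.
\end{theorem}

In Section~\ref{sec:construction} we construct $\omega$-categorical simple theories $T_n$ for $1\le n\le\omega$ and describe forking in them. In Section~\ref{sec:ample} we exhibit a witness for $2$-ampleness. Parts 1 and 3 of the theorem are proved in Section~\ref{sec:low}, and part 2 in Section~\ref{sec:rank}.

We use Hrushovski's $\omega$-categorical amalgamation method, with a predimension which is not submodular. The idea of giving flags a positive weight which cancels the weight of an edge, and of proving submodularity only for suitably closed sets, comes from \cite{MT}. There the edge in question is forced by the rest of the flag. Here it is optional, and so a relation which forks becomes a random graph on certain definable sets.

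\section{Construction and results}\label{sec:construction}

Fix $1\le n\le\omega$. A \emph{level} is an integer $j$ with $1\le j\le n$. The language $L_n$ has a sort $P$ of \emph{points} with a binary relation $E$, and for each level $j$ a sort $V_j$ of \emph{balls of level $j$} with an incidence relation $I_j\subseteq P\times V_j$. For $j>1$ there is also a function $V_j\to V_{j-1}$ assigning to a ball its \emph{parent}. If $I_j(p,c)$ holds, we say that $c$ \emph{contains} $p$ or that $p$ \emph{lies in} $c$. Points and balls are called \emph{vertices}.

\begin{definition}
A \emph{geometry} is an $L_n$-structure, possibly with empty sorts, in which $E$ is symmetric and irreflexive and every point of a ball lies in the parent of that ball. A \emph{flag of level $j$} is an $E$-edge together with a ball of level $j$ containing both of its ends.
\end{definition}

Subgeometries are substructures, so they are closed under taking parents. We write $\langle X\rangle$ for the subgeometry generated by $X$. Put
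\[
t_j=4^{-j},\qquad m_j=8^j,\qquad \eps_j=2^{-8j-11}\quad(0\le j<n),
\]
and $\eps_n=0$ if $n$ is finite. For every level $j$ let $\eta_j=\eps_{j-1}-\eps_j$. Then
\begin{equation}\label{e:const}
0<\eta_j\le\eps_{j-1}=\frac{t_j}{8m_j^2}.
\end{equation}
For a finite geometry $A$, let $E(A)$ be its set of unordered edges and $F_j(A)$ its set of flags of level $j$. We define
\[
\delta(A)=|P(A)|-\eps_0|E(A)|+\sum_j\Bigl(3m_jt_j|V_j(A)|-3t_j|I_j(A)|+\eta_j|F_j(A)|\Bigr).
\]
If $x$ is a point or an edge, let $k_j(x,A)$ be the number of balls of level $j$ in $A$ containing $x$. Let $h(x,A)$ be the largest $j$ with $k_j(x,A)>0$, or $0$ if there is none. Note that $k_j>0$ for all levels $j\le h$. Hence, writing $r^+=\max(r,0)$, a point together with its incidences contributes
\begin{equation}\label{e:point}
t_h-3\sum_jt_j(k_j-1)^+
\end{equation}
to $\delta$, and an edge together with its flags contributes
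\begin{equation}\label{e:edge}
-\eps_h+\sum_j\eta_j(k_j-1)^+ .
\end{equation}
So an edge costs $\eps_0$ by itself, but only $\eps_j$ inside a ball of level $j$.

We first find a family of sets on which $\delta$ behaves well. For a set $S$ of balls, let $\deg_S(q)$ be the number of balls in $S$ containing the point $q$.

\begin{definition}
Let $N$ be a geometry.
\begin{enumerate}
\item $N$ is \emph{sparse} if for every level $j$ and every finite $S\subseteq V_j(N)$
\[\sum_{q\in P(N)}(\deg_S(q)-1)^+\le 6m_j|S|.\]
\item A subgeometry $X$ is \emph{convex} in $N$ if for every level $j$, each ball of level $j$ outside $X$ contains at most $m_j$ points of $X$, and each point outside $X$ lies in at most one ball of level $j$ of $X$.
\end{enumerate}
\end{definition}

Convexity is transitive and is preserved by intersections. We write $\conv(X)$ for the smallest convex set containing $X$. For a finite subgeometry $X$ and $v\notin X$ we measure the failure of convexity at $v$ as follows. If $v$ is a point, put $\kappa(v,X)=\sum_jt_j(k_j(v,X)-1)^+$. If $v$ is a ball of level $j$, put $\kappa(v,X)=t_j$ if $v$ contains more than $m_j$ points of $X$, and $\kappa(v,X)=0$ otherwise.

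\begin{lemma}\label{l:hull}
Let $N$ be finite and sparse. Let $X$ be a subgeometry such that, for all $j$, each ball of level $j$ outside $X$ contains at most $2m_j$ points of $X$. Then
\[\delta(\conv(X))\le\delta(X)-\sum_{v\in N\setminus X}\kappa(v,X).\]
This applies in particular if $X$ is a union of two convex sets.
\end{lemma}

\begin{proof}
We reach $\conv(X)$ by adding one vertex $v$ with $\kappa(v,X)>0$ at a time. If possible we add a ball, of least possible level; its parent is then already in $X$. Otherwise we add a point. The hypothesis on $X$ is preserved, since after a point has been added each remaining ball of level $j$ contains at most $m_j+1$ points. As $\kappa$ is monotone in $X$, it suffices to show that each step lowers $\delta$ by at least $\kappa(v,X)$.

Suppose that $v$ is a ball of level $j$. It contains $s$ points of $X$, where $m_j<s\le2m_j$. By (\ref{e:const}) the change in $\delta$ is at most
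\[3t_j(m_j-s)+2m_j^2\eta_j\le-t_j.\]

Suppose that $v$ is a point. Let $S_j$ be the set of balls of level $j$ in $X$ containing $v$, and let $k_j=|S_j|$. Then
\[\sum_q(\deg_{S_j}(q)-1)^+\le 12m_j(k_j-1)^+.\]
This is trivial if $k_j\le1$ and follows from sparseness otherwise. Since $12m_j\eta_j\le t_j$, we see from (\ref{e:edge}) that the new edges and flags contribute at most $\kappa(v,X)$. By (\ref{e:point}) the change in $\delta$ is at most $t_h-2\kappa(v,X)$, where $h=h(v,X)$. Finally $t_h\le\kappa(v,X)$, because $k_j\ge2$ for some $j\le h$.
\end{proof}

Given subgeometries $A$ and $B$, we call an incidence, edge or flag of $A\cup B$ \emph{crossing} if it is contained neither in $A$ nor in $B$. For finite $A,B$ put
\[\Delta(A,B)=\delta(A)+\delta(B)-\delta(A\cap B)-\delta(A\cup B).\]

\begin{lemma}\label{l:submod}
Let $A,B$ be finite convex subsets of a sparse geometry, and let $N_j$ be the number of crossing incidences of level $j$. Then
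\[\Delta(A,B)\ \ge\ \sum_jt_jN_j+\sum_{e\text{ crossing edge}}\eps_{h(e,A\cup B)}\ \ge\ 0.\]
\end{lemma}

\begin{proof}
The total weight of the crossing incidences, edges and flags is $-\Delta(A,B)$.

Consider first a crossing flag of level $j$ whose edge is not crossing, say with its edge in $B$. Its ball $c$ is in $A\setminus B$, one end of the edge forms a crossing incidence with $c$, and the other end is one of the at most $m_j$ points of $B$ in $c$. Counting the symmetric case as well, there are at most $m_jN_j$ such flags.

Now let $e=\{p,q\}$ be a crossing edge with $p\in A\setminus B$ and $q\in B\setminus A$. By convexity, $q$ lies in at most one ball of level $j$ of $A$, and $p$ in at most one of $B$. So $k_j(e,A\cup B)\le2$. If equality holds, the two balls are some $c\in A\setminus B$ and $c'\in B\setminus A$. Both belong to the set $S$ of balls of level $j$ which occur in crossing incidences. Given $p$, the ball $c'$ is determined, there are at most $\deg_S(p)-1$ choices for $c$, and then at most $m_j$ choices for $q$. As $|S|\le N_j$, sparseness shows that at most $6m_j^2N_j$ crossing edges have $k_j=2$. By (\ref{e:edge}) we obtain
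\[\Delta(A,B)\ge\sum_j(3t_j-7m_j^2\eta_j)N_j+\sum_e\eps_{h(e,A\cup B)},\]
and the lemma follows from (\ref{e:const}).
\end{proof}

\begin{definition}
A convex subset $Z$ of a geometry $N$ is \emph{strong} in $N$ if $\delta(Y)\ge\delta(Y\cap Z)$ for all finite convex $Y\subseteq N$. It is \emph{closed} in $N$ if moreover equality holds only when $Y\subseteq Z$.
\end{definition}

Directly from the definition, both notions are transitive and are preserved by intersections and directed unions. If $Z$ is strong (closed) in $N$ and $X$ is convex in $N$, then $Z\cap X$ is strong (closed) in $X$.

\begin{lemma}\label{l:criterion}
A convex subset $Z$ of a finite sparse geometry is closed if and only if $\delta(Y)>\delta(Z)$ for all convex $Y\supsetneq Z$.
\end{lemma}

\begin{proof}
The condition is clearly necessary. If it holds and $Y\not\subseteq Z$ is convex, then Lemmas~\ref{l:submod} and~\ref{l:hull} give
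\[\delta(Y)-\delta(Y\cap Z)\ge\delta(Y\cup Z)-\delta(Z)\ge\delta(\conv(Y\cup Z))-\delta(Z)>0.\qedhere\]
\end{proof}

If two geometries $B,C$ meet in a common subgeometry $A$, their \emph{free amalgam} $B\otimes_AC$ is the geometry on $B\cup C$ whose edges and incidences are those of $B$ and those of $C$.

\begin{lemma}\label{l:free}
Let $B,C$ be finite and sparse, let $A$ be strong in $B$, and put $D=B\otimes_AC$.
\begin{enumerate}
\item $D$ is sparse and $C$ is strong in $D$.
\item If $A$ is closed in $C$, then $B$ is closed in $D$.
\item If $W$ is closed in $C$ and $W\cap A$ is closed in $B$, then $W$ is closed in $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S\subseteq V_j(D)$ and put $X=A\cup\langle S\cap B\rangle\subseteq B$. A ball of level $i$ in $X\setminus A$ contains $s\le m_i$ points of $A$. So it contributes at most
\[3m_it_i-3t_is+\eta_im_is\le3\cdot2^i-t_is\]
to $\delta(X)-\delta(A)$. Since $\sum_{1\le i\le j}3\cdot2^i\le6m_jt_j$, it follows that
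\[\delta(X)-\delta(A)\le6m_jt_j|S\setminus C|-t_j\sum_{q\in P(A)}\deg_{S\setminus C}(q).\]
As $X$ has the same points as $A$, Lemma~\ref{l:hull} applies to $X$ in $B$. Together with $\delta(\conv(X))\ge\delta(A)$ it yields
\[\sum_{q\in P(A)}\deg_{S\setminus C}(q)+\sum_{q\in P(B)\setminus A}(\deg_S(q)-1)^+\le6m_j|S\setminus C|.\]
Adding the sparseness inequality for $S\cap C$ in $C$, we see that $D$ is sparse.

Every flag of $D$ lies in $B$ or in $C$. Hence for every subgeometry $Y$ of $D$
\[\delta(Y)=\delta(Y\cap B)+\delta(Y\cap C)-\delta(Y\cap A).\]
If $Y$ is convex in $D$, then $Y\cap B$ is convex in $B$ and $Y\cap C$ is convex in $C$. Also $C$ is convex in $D$ because $A$ is convex in $B$, and symmetrically. This proves 1 and 2. In 3 we have $\delta(Y)\ge\delta(Y\cap C)\ge\delta(Y\cap W)$ for convex $Y$. If equality holds throughout, then $Y\cap C\subseteq W$ and $\delta(Y\cap B)=\delta(Y\cap A)=\delta(Y\cap W\cap A)$, so $Y\cap B\subseteq W$ as well.
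\end{proof}

The second condition in the next definition takes the place of Hrushovski's control function.

\begin{definition}
Let $\K_n$ be the class of finite sparse geometries $A$ such that
\begin{enumerate}
\item $\emptyset$ and all $\langle v\rangle$, $v\in A$, are closed in $A$;
\item every closed $X\subseteq A$ with $|X|\ge2$ has a proper closed subset with at least $|X|/4$ elements.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:class}
\begin{enumerate}
\item A closed subset of a member of $\K_n$ is in $\K_n$.
\item A finite sparse geometry is in $\K_n$ if it is the union of at most four closed subsets which are in $\K_n$.
\item For each $r$ there are, up to isomorphism, only finitely many $A\in\K_n$ with $\delta(A)\le r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 is clear. In part 2 the first condition follows by transitivity. For the second, a closed set $X$ is either contained in one of the given sets, or its intersections with them are proper closed subsets which cover $X$.

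For part 3, note that $\delta(A)\ge\delta(\langle c\rangle)\ge2^j$ if $A$ has a ball $c$ of level $j$. So the levels occurring in $A$ are bounded in terms of $r$. Hence there is $\gamma>0$, depending only on $r$, such that $\delta$ takes its values in $\gamma\mathbb N$ on closed subsets of $A$. Since $\delta$ is strictly increasing on closed sets, the second condition gives $|A|\le4^{r/\gamma}$.
\end{proof}

By Lemmas~\ref{l:free} and~\ref{l:class}, the class $\K_n$ has the amalgamation property for closed embeddings. So it has a Hrushovski limit $M_n$. This is a countable geometry with the following properties:
\begin{itemize}
\item every finite subset is contained in a finite closed subset, and the finite closed subsets are in $\K_n$;
\item if $A$ is closed in $M_n$ and in $B\in\K_n$, then $B$ embeds over $A$ as a closed subset of $M_n$;
\item isomorphisms between finite closed subsets extend to automorphisms.
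\end{itemize}
Let $T_n$ be its theory. We write $\cl(X)$ for the smallest closed set containing $X$, and $d(X)=\delta(\cl(X))$ for finite $X$.

If $Y\supseteq X$ is finite and convex, then $d(X)\le\delta(Y)$. Indeed, among the convex sets between $X$ and $\cl(Y)$ on which $\delta$ is least, a maximal one is closed by Lemma~\ref{l:criterion}, and so its predimension is at least $d(X)$. Hence for finite convex sets $X,Y$ we have
\begin{equation}\label{e:d}
d(X\cup Y)\le\delta(\conv(X\cup Y))\le\delta(X\cup Y)\le\delta(X)+\delta(Y)-\delta(X\cap Y).
\end{equation}
In particular $d$ is nonnegative, monotone and submodular.

\begin{proposition}
The theory $T_n$ is $\omega$-categorical.
\end{proposition}

\begin{proof}
The function $d$ is bounded on any finite product of sorts. By Lemma~\ref{l:class} and homogeneity, the automorphism group of $M_n$ has finitely many orbits on this product.
\end{proof}

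From now on we work in a monster model $\M$ of $T_n$. It is back-and-forth equivalent to $M_n$, so everything said about finite subsets of $M_n$ holds in $\M$. The operator $\cl$ is finitary and $\cl(X)\subseteq\acl(X)$. For finite $a,B$ put $d(a/B)=d(aB)-d(B)$. This does not increase when $B$ grows, and it vanishes exactly when $a\subseteq\cl(B)$. For arbitrary $B$ let $d(a/B)$ be the infimum of $d(a/B_0)$ over the finite $B_0\subseteq B$. Then $d(ab/C)=d(a/bC)+d(b/C)$.

\begin{definition}\label{d:ind}
We write $A\ind_CB$ if $\cl(AC)\cap\cl(BC)=\cl(C)$ and $d(a/BC)=d(a/C)$ for all finite $a\subseteq A$.
\end{definition}

By additivity this relation is symmetric, and it is unchanged if $A,B,C$ are replaced by $\cl(AC),\cl(BC),\cl(C)$. Our next aim is to show that it is nonforking independence. Independent sets may be joined by edges, and the following two lemmas control these edges.

\begin{definition}
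Let $A,B$ be subgeometries of a geometry, each isomorphic to a closed subset of $\M$, and suppose that $C=A\cap B$ is closed in both. We call $A\cup B$ \emph{almost free} if there is no crossing incidence and every crossing edge lies in a ball of $C$ of each level.
\end{definition}

In this situation $\cl$ and $d$ make sense inside $A$ and inside $B$.

\begin{lemma}\label{l:almost}
Let $A\cup B$ be almost free and let $B_0$ be closed in $B$ with $C=A\cap B\subseteq B_0$. Let $Y\subseteq A\cup B$ be finite, with $Y\cap A$ convex in $A$ and $Y\cap B$ convex in $B$, and put $Y_0=Y\cap(A\cup B_0)$. Then
\[\delta(Y)-\delta(Y_0)\ge d(Y\cap B/B_0),\]
and $\delta(Y)>\delta(Y_0)$ unless $Y=Y_0$.
\end{lemma}

\begin{proof}
Put $Y_B=Y\cap B$. Let $p\in Y_B\setminus B_0$ be an end of a crossing edge. As $C$ is convex in $B$, the point $p$ lies in exactly one ball $c_j(p)\in C$ of each level $j$. Every crossing edge at $p$ lies in these balls and in no others. By (\ref{e:edge}),
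\[\delta(Y)-\delta(Y_0)=\delta(Y_B)-\delta(Y\cap B_0)-\sum_pr_p\,\eps_{h(p)},\]
where $p$ ranges over these points, $h(p)=h(p,Y\cap C)$, and $r_p$ is the number of crossing edges of $Y$ at $p$. We may omit the points with $h(p)=n$. For the others, put $j=h(p)+1$. The ball $c_j(p)$ is outside the convex set $Y\cap A$, so $r_p\le m_j$ and $r_p\eps_{h(p)}\le t_j$.

Choose a finite closed $K\subseteq B_0$ containing $Y\cap B_0$ and all these balls $c_{h(p)+1}(p)$. Then $Y_B\cap K=Y\cap B_0$, and the incidence of $p$ with $c_{h(p)+1}(p)$ is crossing for the pair $Y_B,K$. By Lemma~\ref{l:submod} the sum above is at most $\Delta(Y_B,K)$. Therefore
\[\delta(Y)-\delta(Y_0)\ge\delta(Y_B\cup K)-\delta(K)\ge d(Y_B/K)\]
by (\ref{e:d}). The last term is at least $d(Y_B/B_0)$, and it is positive unless $Y_B\subseteq B_0$.
\end{proof}

\begin{lemma}\label{l:structure}
Let $A,B\subseteq\M$ be closed, $C=A\cap B$ and $A\ind_CB$. Then $A\cup B$ is almost free and strong in $\M$.
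\end{lemma}

\begin{proof}
Let $a\subseteq A$ and $b\subseteq B$ be finite and let $\theta>0$. Choose a finite $C_1\subseteq C$ with $d(a/C_1)<d(a/C)+\theta$. Put $A'=\cl(aC_1)$, $B'=\cl(bC_1)$ and $H=\conv(A'\cup B')$. Then
\[\delta(A')-\delta(A'\cap B')\le d(a/C_1)<d(a/B')+\theta=d(H)-\delta(B')+\theta.\]
In other words,
\[\Delta(A',B')+\bigl(\delta(A'\cup B')-\delta(H)\bigr)+\bigl(\delta(H)-d(H)\bigr)<\theta.\]
All three summands are nonnegative, so each is less than $\theta$.

We are free to choose $a,b$ and $\theta$. By Lemma~\ref{l:submod}, a crossing incidence of level $j$ within $ab$ would make the first summand at least $t_j$. So $A\cup B$ has no crossing incidence, and all balls of $A\cup B$ containing a crossing edge are in $C$. If for some crossing edge these balls all had level at most $h<n$, the first summand would be at least $\eps_h>0$ once $ab$ contains the edge. Hence $A\cup B$ is almost free.

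Similarly, if a vertex outside $A\cup B$ violated convexity at level $j$, then by Lemma~\ref{l:hull} the second summand would be at least $t_j$ for all large enough $a,b$. So $A\cup B$ is convex and $H\subseteq A\cup B$.

Finally let $Y$ be finite and convex, and take $a=Y\cap A$ and $b=Y\cap B$. Then $Y\cap(A\cup B)=Y\cap H$, and by (\ref{e:d})
\[\delta(Y)-\delta(Y\cap H)\ge d(Y\cup H)-\delta(H)\ge d(H)-\delta(H)>-\theta.\]
As $\theta$ was arbitrary, $A\cup B$ is strong.
\end{proof}

We can now prove the independence theorem over arbitrary closed sets.

\begin{proposition}\label{p:IT}
Let $B_1,B_2\subseteq B$ be closed sets and $C=B_1\cap B_2$. Let $A_1,A_2\supseteq C$ be enumerated closed sets with $A_1\equiv_CA_2$ and $A_i\ind_CB_i$. Then there is $A^*$ with $A^*\equiv_{B_i}A_i$ for $i=1,2$ and $A^*\ind_CB$.
\end{proposition}

\begin{proof}
Let $A$ be an abstract copy of $A_1\cong A_2$ with $A\cap B=C$. Let $D_i$ be a copy of $\cl(A_iB_i)$ over $B_i$ in which $A_i$ is replaced by $A$, chosen so that $D_i\cap B=B_i$ and $D_1\cap D_2=A$. Give $F=A\cup B$ the edges and incidences it inherits from $B$, $D_1$ and $D_2$. By Lemma~\ref{l:structure}, $F$ is almost free and $A\cup B_i$ is strong in $D_i$. Since there are no crossing incidences, the sets $A$, $B$ and $A\cup B_i$ are convex in $F$.

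Let $X_i\subseteq D_i$ be finite closed sets. Then $Z_i=X_i\cap(A\cup B_i)$ is strong in $X_i$. Let $a\subseteq A$ and $b\subseteq B$ be any finite sets with $X_i\cap A\subseteq a$ and $X_i\cap B_i\subseteq b$ for $i=1,2$.

\medskip\noindent
{\bf Claim 1:} \emph{There are finite closed sets $a\subseteq A'\subseteq A$ and $b\subseteq B'\subseteq B$ with $A'\cap C=B'\cap C$.}

\medskip\noindent
Starting from $C'=\emptyset$, replace $C'$ alternately by $\cl(aC')\cap C$ and by $\cl(bC')\cap C$. The quantity
\[d(aC')+d(b/C')=d(bC')+d(a/C')\]
never increases, and it bounds $\delta(C')$. By Lemma~\ref{l:class} the process becomes stationary. Put $A'=\cl(aC')$ and $B'=\cl(bC')$.

\medskip
Let $G=A'\cup B'$, as a subgeometry of $F$. It has the same incidences as $A'\otimes_{C'}B'$, so it is sparse.

\medskip\noindent
{\bf Claim 2:} \emph{The sets $A'$, $B'$, $Z_1$ and $Z_2$ are closed in $G$.}

\medskip\noindent
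They are convex in $F$, hence in $G$. For $A'$ the claim follows from Lemma~\ref{l:almost} with $B_0=C$, and for $B'$ by symmetry. Let $Y\supseteq Z_i$ be convex in $G$. Then $Y_0=Y\cap(A\cup B_i)$ is a union of two convex subsets of $D_i$, and its convex hull $H$ in $D_i$ is contained in $A\cup B_i$. Lemmas~\ref{l:almost} and~\ref{l:hull} and the closedness of $X_i$ give
\[\delta(Y)\ge\delta(Y_0)\ge\delta(H)\ge\delta(H\cap X_i)=\delta(Z_i).\]
If equality holds throughout, then $Y=Y_0\subseteq H\subseteq X_i$, so $Y=Z_i$. Thus $Z_i$ is closed by Lemma~\ref{l:criterion}.

\medskip
Now put
\[U=X_2\otimes_{Z_2}(X_1\otimes_{Z_1}G).\]
The sets $A'\cap Z_i=A\cap X_i$, $B'\cap Z_i=B_i\cap X_i$ and $Z_1\cap Z_2=(X_1\cap A)\cap(X_2\cap A)$ are closed in $X_i$. By Lemma~\ref{l:free}, the inner amalgam is sparse and has $A',B',X_1,Z_2$ as closed subsets. By the same lemma, $U$ is sparse, $A',B',X_1,X_2$ are closed in $U$, and $G$ is strong in $U$. So $U\in\K_n$ by Lemma~\ref{l:class}, and there is a closed embedding $f\colon U\to\M$ over $B'$.

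By homogeneity, $f(X_i\cap A)$ has the same type over $X_i\cap B_i$ as the corresponding part of $A_i$. Also $f(A'\setminus C)$ is disjoint from $B'$. Let $a'\subseteq A'$ and let $X$ be the closure of $a'B'$ in $U$. Using Lemma~\ref{l:almost} with the roles of $A$ and $B$ exchanged, we get
\[d(f(a')/B')=\delta(X)-\delta(B')\ge\delta(X\cap G)-\delta(B')\ge d(a'/C),\]
where the last term is computed in $A$.

By $\omega$-categoricity each condition $d(x/y)\ge r$ on finite tuples is definable. Since $X_1,X_2,a,b$ can be taken arbitrarily large, compactness gives $A^*$ such that $A^*\equiv_{B_i}A_i$, $A^*\cap B=C$ and $d(a^*/B)\ge d(a^*/C)$ for all finite $a^*\subseteq A^*$.
\end{proof}

\begin{theorem}\label{t:simple}
The theory $T_n$ is simple and $\ind$ is nonforking independence. If $n$ is finite, then $a\ind_CB$ if and only if $d(a/BC)=d(a/C)$, and $T_n$ is supersimple with $\SU(a/C)\le d(a/C)/\eps_{n-1}$.
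\end{theorem}

\begin{proof}
By the theorem of Kim and Pillay \cite{KP}, it suffices for the first assertion to verify invariance, symmetry, finite character, local character, extension, full transitivity and the independence theorem over models. The first three are clear. Models are closed, so the independence theorem follows from Proposition~\ref{p:IT}. Extension is the case $B_1=B_2=C$ of that proposition.

For local character let $a$ be finite, and choose a countable $C_0\subseteq B$ with $d(a/C_0)=d(a/B)$. Choose countable sets $C_k\subseteq C_{k+1}\subseteq B$ with $\cl(aC_k)\cap\cl(B)\subseteq\cl(C_{k+1})$. Then $a\ind_CB$ for $C=\bigcup_kC_k$.

Full transitivity says that for $C\subseteq B_0\subseteq B$ we have $A\ind_CB$ if and only if $A\ind_CB_0$ and $A\ind_{B_0}B$. We may assume that all four sets are closed and $C\subseteq A$. The only point which is not immediate is that $A\ind_CB$ implies $\cl(AB_0)\cap B=B_0$. Let $W\subseteq A\cup B_0$ be finite, and put $X=\cl(W)$, $Y=X\cap(A\cup B)$ and $Y_0=X\cap(A\cup B_0)$. By Lemma~\ref{l:structure} and (\ref{e:d}),
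\[\delta(Y)\le\delta(X)=d(Y_0)\le\delta(Y_0).\]
So $Y=Y_0$ by Lemma~\ref{l:almost}, which means that $X\cap B\subseteq B_0$.

If $n$ is finite, all values of $d$ are multiples of $\eps_{n-1}$. In particular $d(x/C)=0$ implies $x\in\cl(C)$. For $x\in\cl(aC)\cap\cl(BC)$ we have $d(a/C)\ge d(x/C)+d(a/BC)$. So the first condition in Definition~\ref{d:ind} follows from the second, and every forking extension lowers $d$ by at least $\eps_{n-1}$.
\end{proof}

\section{Ampleness}\label{sec:ample}

The applications rest on the fact that balls contain arbitrary graphs.

\begin{lemma}\label{l:graph}
Let $j$ be a level and let $S$ be a finite graph whose maximal degree $r$ satisfies $r\eps_j<t_j$. Then there are a ball $c\in V_j(\M)$ and a copy of $S$ consisting of points of $c$ with the following property. For $0\le i\le j$ let $C_i$ be the set of balls of $\langle c\rangle$ of level at most $i$. If $S'\subseteq S$, and $i=j$ or $|S'|<m_{i+1}$, then $C_i\cup S'$ is closed.
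\end{lemma}

\begin{proof}
Consider the abstract geometry $C_j\cup S$ in which all points lie in all balls. It has at most one ball of each level, so it is sparse. Its convex subsets are the sets $C_k\cup S''$ with $k=j$ or $|S''|\le m_{k+1}$.

Let $C_i\cup S'$ be as in the statement. Pass to a convex superset $C_k\cup S''$ by adding first the balls and then the points. A ball of level $l>i$ raises $\delta$ by at least $3t_l(m_l-|S'|)>0$. A point raises $\delta$ by at least $t_j-r\eps_j>0$ if $k=j$, and by at least $t_k-m_{k+1}\eps_k>0$ if $k<j$. So $C_i\cup S'$ is closed by Lemma~\ref{l:criterion}.

In particular $\emptyset$ and all $\langle v\rangle$ are closed. Moreover a closed set remains closed if we remove a point or, when it has no points, its ball of highest level. Hence $C_j\cup S\in\K_n$, and it embeds into $\M$ as a closed set.
\end{proof}

\begin{lemma}\label{l:stp}
If $C$ is closed and $a_1\equiv_Ca_2$, then $a_1$ and $a_2$ have the same type over $\acleq(C)$.
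\end{lemma}

\begin{proof}
Choose $b_i$ with the same strong type over $C$ as $a_i$, such that $a_i\ind_Cb_i$ and $b_1\ind_Cb_2$. Proposition~\ref{p:IT} gives $a$ with $a\equiv_{Cb_i}a_i$ for $i=1,2$. Then $a$ is equivalent to both $b_1$ and $b_2$ under every $C$-definable finite equivalence relation.
\end{proof}

\begin{definition}
A simple theory is \emph{$2$-ample} if, possibly after naming parameters, there are $a_0,a_1,a_2$ such that
\begin{enumerate}
\item $\acleq(a_0)\cap\acleq(a_1)=\acleq(\emptyset)$;
\item $\acleq(a_0a_1)\cap\acleq(a_0a_2)=\acleq(a_0)$;
\item $a_2\nind a_0$ and $a_2\ind_{a_1}a_0$.
\end{enumerate}
\end{definition}

\begin{theorem}
For finite $n$ the theory $T_n$ is $2$-ample.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{l:graph} with $j=n$ to the graph on $\{p,p',q,q'\}$ whose edges are $\{p,q\}$ and $\{p,q'\}$. We claim that $(p,c,q)$ is a witness. We have $d(q/p)=1-\eps_0<d(q)$ and $d(q/cp)=t_n=d(q/c)$, which gives condition 3.

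By Lemma~\ref{l:stp}, $p$ and $p'$ have the same type over $\acleq(c)$. So every element of $\acleq(p)\cap\acleq(c)$ is also algebraic over $p'$. Since $d(pp')=2$ we have $p\ind p'$, and condition 1 follows. Likewise $q$ and $q'$ have the same type over $\acleq(pc)$, so every element of $\acleq(pc)\cap\acleq(pq)$ is algebraic over $pq'$. Since $d(q/pq')=1-\eps_0$ we have $q\ind_pq'$, and condition 2 follows.
\end{proof}

\section{Stable forking and lowness}\label{sec:low}

Let $\Gamma_n$ be the graph $(P(M_n),E)$. It is $\omega$-categorical and simple, because it is definable in $M_n$ without parameters. For finite $n$ it is supersimple of SU-rank at most $1/\eps_{n-1}$. Indeed, the existence of a dividing chain of a given finite length is equivalent to the existence of a tree of instances of formulas with consistent branches and uniformly inconsistent sets of siblings, and such a tree in $\Gamma_n$ is also one in $M_n$. In particular $\Gamma_1$ has SU-rank at most $2^{11}$.

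\begin{definition}
A simple theory has \emph{stable forking} if, whenever $C\subseteq B$ and $a\nind_CB$, there is a formula $\psi(x,b)\in\tp(a/B)$ which forks over $C$ and such that $\psi(x,y)$ is stable.
\end{definition}

The following observation is standard (see \cite{Mu}).

\begin{lemma}\label{l:order}
Let $T$ be an $\omega$-categorical simple theory in which the relation $x\nind y$, for some finite tuples of variables $x,y$, has the order property. Then $T$ does not have stable forking, even after naming an arbitrary set $C$ of parameters.
\end{lemma}

\begin{proof}
Take a sequence $(a_ib_i)_{i<\omega}$, independent from $C$, with $a_i\nind b_j$ if and only if $i<j$. These conditions are type-definable over $C$, so we may assume that the sequence is $C$-indiscernible. We have $a_0\nind_Cb_1$ and $a_1\ind_Cb_0$. If a stable formula $\psi(x,y)$ over $C$ holds of $(a_0,b_1)$, then it holds of $(a_1,b_0)$. So $\psi(x,b_0)$ does not fork over $C$, and neither does $\psi(x,b_1)$.
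\end{proof}

\begin{theorem}\label{t:unstable}
For $1\le n\le\omega$, the relation $x\nind y$ between points has the independence property, both in $M_n$ and in $\Gamma_n$. Hence neither structure has stable forking.
\end{theorem}

\begin{proof}
Let $S$ be any finite graph. Lemma~\ref{l:graph} applies to $S$, with $j=n$ if $n$ is finite and with $j$ large if $n=\omega$. Any two distinct points $p,q$ of the resulting copy of $S$ form a closed set. Hence $d(p/q)=1-\eps_0$ if they are adjacent, and $d(p/q)=1=d(p)$ otherwise. So $p\nind q$ if and only if $E(p,q)$. As $S$ was arbitrary, forking has the independence property in $T_n$.

All points have the same type in $T_n$. So a formula $\psi(x,q)$ in the language of graphs divides over $\emptyset$ in the graph if and only if it does so in $T_n$. Thus points which are independent in $T_n$ are independent in the graph. On the other hand $E(x,q)$ divides over $\emptyset$, since by (\ref{e:d}) it implies $d(x/q)\le1-\eps_0$. Hence in the graph, too, forking agrees with $E$ on distinct points of $S$.
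\end{proof}

We now turn to lowness, using the definition in \cite{Pa}.

\begin{definition}
A formula $\varphi(x,y)$ \emph{divides $k$ times} if there are $b_0,\ldots,b_{k-1}$ such that $\bigwedge_{i<k}\varphi(x,b_i)$ is consistent and each $\varphi(x,b_i)$ divides over $b_0\ldots b_{i-1}$. It is \emph{low} if for some $k$ it does not divide $k$ times. A simple theory is \emph{low} if all formulas are low.
\end{definition}

\begin{theorem}\label{t:nonlow}
The formula $E(x,y)$ is not low in $M_\omega$ or in $\Gamma_\omega$.
\end{theorem}

\begin{proof}
Given $k\ge1$, choose $j$ with $k<t_j/\eps_j=2^{6j+11}$. Apply Lemma~\ref{l:graph} to graphs without edges. By compactness there are a ball $c$ of level $j$ and distinct pairwise nonadjacent points $b_i$, $i<\omega$, in $c$ such that $\langle c\rangle$ together with any finite set of the $b_i$ is closed. By homogeneity $(b_i)_{i<\omega}$ is indiscernible. Lemma~\ref{l:graph} also applies to the star with $k$ leaves. So, by homogeneity again, $\bigwedge_{i<k}E(x,b_i)$ is consistent.

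Suppose that $p$ is adjacent to $b_0,\ldots,b_{N-1}$, and let $X=\langle c\rangle\cup\{b_0,\ldots,b_{N-1}\}$. Then $p\notin X$, and by (\ref{e:d}), (\ref{e:point}) and (\ref{e:edge})
\[0\le d(p/X)\le\delta(X\cup\{p\})-\delta(X)\le1-N\eps_j.\]
So $\{E(x,b_i):i<\omega\}$ is inconsistent. The sequence $(b_l)_{l\ge i}$ therefore shows that $E(x,b_i)$ divides over $b_0\ldots b_{i-1}$, in $T_\omega$ as well as in the graph. Hence $E(x,y)$ divides $k$ times.
\end{proof}

\section{Ranks and types}\label{sec:rank}

It is known that instability of forking in finite rank can be transferred to the pregeometry of a partial type of rank $1$ (see \cite[Fact 1]{Mu}). In $T_1$ this can be done explicitly, and it completes the proof of Theorem~\ref{t:main}.

\begin{theorem}\label{t:rankone}
There is an $\omega$-categorical structure of SU-rank $1$ in which the relation $\bar x\nind\bar y$ between tuples of length $2^{11}$ has the independence property.
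\end{theorem}

\begin{proof}
Let $n=1$ and $w=2^{11}=1/\eps_0$. Let $K$ be the complete bipartite graph with two sides of size $w$, considered as a geometry without balls. A subset with $r$ points on one side and $s$ on the other has predimension
\[r+s-\frac{rs}{w}=w-\frac{(w-r)(w-s)}{w}.\]
So the closed subsets are $K$ itself and those with $r,s<w$. It follows that $K\in\K_1$, and we may assume that $K$ is closed in $\M$. Write its sides as $\bar ap$ and $\bar b$, where $p$ is a single point. Then $\bar a$ is closed and $\cl(\bar ap)=K=\cl(\bar a\bar b)$. Moreover $d(p/\bar a)=1$, so $p\ind\bar a$.

Let $D$ be the set of common neighbours of the $w-1$ points of $\bar a$, equipped with all $\bar a$-definable relations. It contains $\bar b$, so it is infinite, and its theory is $\omega$-categorical and simple. For $x\in D$ we have $d(x/\bar a)\le\eps_0$ by (\ref{e:d}), and hence $\SU(x/\bar a)\le1$ by Theorem~\ref{t:simple}. So the structure $D$ has SU-rank $1$. For tuples from $D$, independence in $D$ agrees with independence over $\bar a$ in $T_1$, since both are given by algebraic closure over $\bar a$.

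Let $S$ be any nonempty finite graph, embedded in a ball $c$ as in Lemma~\ref{l:graph}. The type of $sc$ is the same for all $s\in S$. So we can choose tuples $\bar a_s$ with $\bar a_ss\equiv\bar ap$ and $\bar a_s\ind sc$, such that $\tp(\bar a_ssc)$ does not depend on $s$. Apply Proposition~\ref{p:IT} repeatedly, with $B_1=\{c\}\cup S'$ and $B_2=\{c,s\}$ for $s\in S\setminus S'$. This gives $\bar a'$ with $\bar a'\equiv_{sc}\bar a_s$ for all $s\in S$ and $\bar a'\ind_cS$. Hence $\bar a'\ind S$. After applying an automorphism we may assume that $\bar a'=\bar a$.

Each $s\in S$ is now interalgebraic over $\bar a$ with a tuple $\bar b_s\in D^w$. For distinct $s,s'\in S$ we have
\[\bar b_s\nind_{\bar a}\bar b_{s'}\iff s\nind_{\bar a}s'\iff s\nind s'\iff E(s,s').\]
So every finite graph is induced by the forking relation on $D^w$.
\end{proof}

The theorems of \cite{PW} and \cite{Pa} quoted in the introduction now give the following.

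\begin{corollary}
None of the graphs $\Gamma_n$, $1\le n\le\omega$, is CM-trivial, and neither is the structure of SU-rank $1$ in Theorem~\ref{t:rankone}.
\end{corollary}

We have not tried to optimize the constants, and we do not know whether forking can be unstable between types of SU-rank $3$.

\begin{thebibliography}{99}

\bibitem{BMZ} A. Baudisch, A. Martin-Pizarro, M. Ziegler, Ample hierarchy, Fund. Math. 224 (2014), 97--153.

\bibitem{BP} A. Baudisch, A. Pillay, A free pseudospace, J. Symb. Logic 65 (2000), 443--460.

\bibitem{CW} E. Casanovas, F. O. Wagner, Local supersimplicity and related concepts, J. Symb. Logic 67 (2002), 744--758.

\bibitem{DM} G. Day, S. Mutchnik, On the notion of a patterning property in model theory, arXiv:2606.18533.

\bibitem{Ev} D. M. Evans, $\aleph_0$-categorical structures with a predimension, Ann. Pure Appl. Logic 116 (2002), 157--186.

\bibitem{FM} J. Freitag, S. Mutchnik, A counterexample to the stable forking conjecture, arXiv:2609.00436.

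\bibitem{KP} B. Kim, A. Pillay, Simple theories, Ann. Pure Appl. Logic 88 (1997), 149--164.

\bibitem{MT} I. M\"uller, K. Tent, Building-like geometries of finite Morley rank, arXiv:1606.06030.

\bibitem{Mu} S. Mutchnik, Reducing stable forking dependence to finitely many pregeometries, arXiv:2607.09069.

\bibitem{Pa} D. Palac\'in, On $\omega$-categorical simple theories, Arch. Math. Logic 51 (2012), 709--717.

\bibitem{PW} D. Palac\'in, F. O. Wagner, Elimination of hyperimaginaries and stable independence in simple CM-trivial theories, Notre Dame J. Form. Log. 54 (2013), 541--551.

\bibitem{Pe} A. Peretz, Geometry of forking in simple theories, J. Symb. Logic 71 (2006), 347--359.

\bibitem{Te} K. Tent, The free pseudospace is $n$-ample, but not $(n+1)$-ample, J. Symb. Logic 79 (2014), 410--428.

\end{thebibliography}

\end{document}
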